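\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3cm, bottom=3.5cm, left=2.5cm, right=2.5cm]{geometry}

\def\Z{{\mathbb{Z}}}
\def\P{{\mathbb{P}}}
\def\E{{\mathbb{E}}}
\def\one{{\mathbf 1}}
\def\lra{\leftrightarrow}
\def\nlra{\nleftrightarrow}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Kesten's incipient infinite cluster exists in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Kesten's incipient infinite cluster exists for Bernoulli bond percolation on $\Z^d$ for every $d\geq 2$. The critical measure conditioned on a connection to distance $n$ converges as $n\to\infty$, the supercritical measure conditioned on a connection to infinity converges as $p\searrow p_c$, and the limits agree. No quasi-multiplicativity or mean-field assumption is made. The same holds for the product of $\Z^d$ with a finite graph, and the second limit exists on every unimodular quasi-transitive graph with $p_c<1$.
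\end{abstract}

\section{Introduction}

Let $G$ be an infinite connected graph with vertex set $V$, graph metric $\rho$ and degrees at most $\Delta$. We write $B(v,n)$ and $S(v,n)$ for the ball and the sphere of radius $n$ around $v$. Let $\P_p$ be the law of Bernoulli bond percolation on $G$, $p_c$ its critical parameter, and $C(v)$ the open cluster of $v$. Paths are always self-avoiding. We write $X\lra Y$ if an open path joins the sets $X$ and $Y$, and $X\lra\infty$ if an infinite open path starts in $X$. We add ``off $K$'' if the path must have no vertex in $K$.

This paper is about the limits
\begin{equation}\label{eq:limits}
\lim_{n\to\infty}\P_{p_c}\left[E~|~w\lra S(w,n)\right]\quad\text{and}\quad
\lim_{p\searrow p_c}\P_p\left[E~|~w\lra\infty\right],
\end{equation}
for $w\in V$ and cylinder events $E$. When they exist and agree, they define the \emph{incipient infinite cluster} (IIC) measure. Kesten \cite{Kesten} constructed it for planar lattices. In high dimensions, versions of the IIC were obtained with the lace expansion by van der Hofstad and J\'arai \cite{HJ} and by Heydenreich, van der Hofstad and Hulshof \cite{HHH}. Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} then proved that both limits exist and agree when $d>6$ and the critical two-point function is of order $|x|^{2-d}$, which covers $\Z^d$ for $d\geq 11$.

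For low dimensions, Basu and Sapozhnikov \cite[Theorem~1.1]{BS} reached the same conclusion under two assumptions: uniqueness of the infinite cluster, and quasi-multiplicativity of crossing probabilities uniformly in $p\in[p_c,p_c+\delta]$. They verified these for the slabs $\Z^2\times\{0,\ldots,k\}^{d-2}$, and conjectured that quasi-multiplicativity holds on $\Z^d$ for $d<6$ and fails for $d>6$. Cai and Ding \cite{CD} carried out their programme for the metric graph Gaussian free field. For Bernoulli percolation on $\Z^d$ with $3\leq d\leq 10$, neither limit in \eqref{eq:limits} was, to our knowledge, known to exist.

\medskip

Our main result gives the conclusion of \cite{BS} on all these lattices unconditionally.

\begin{theorem}\label{thm:main}
Let $G=\Z^d$ with $d\geq 2$ or, more generally, let $G$ be the Cartesian product $\Z^d\times H$ with a finite connected graph $H$. For every $w\in V$ and every cylinder event $E$, both limits in \eqref{eq:limits} exist, and they are equal. Moreover,
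\begin{equation}\label{eq:ratio}
\lim_{n\to\infty}\frac{\P_{p_c}[w\lra S(w,n+1)]}{\P_{p_c}[w\lra S(w,n)]}=1.
\end{equation}
\end{theorem}

The second limit needs less structure. Let $\Gamma$ be a group of automorphisms of $G$ with finitely many orbits, represented by $o_1,\ldots,o_k$. We call $\Gamma$ \emph{unimodular} if it satisfies the mass-transport principle: there are $\lambda_1,\ldots,\lambda_k>0$ such that
\begin{equation}\label{eq:mtp}
\sum_j\lambda_j\sum_{z\in V}f(o_j,z)=\sum_j\lambda_j\sum_{x\in V}f(x,o_j)
\end{equation}
for every $f\geq0$ invariant under the diagonal action of $\Gamma$; see \cite{BLPS}. A graph admitting such a group is \emph{unimodular quasi-transitive}. All Cayley graphs are examples, and so is $\Z^d\times H$ with its translations.

\begin{theorem}\label{thm:unimod}
If $G$ is unimodular quasi-transitive and $p_c<1$, then the second limit in \eqref{eq:limits} exists for every $w\in V$ and every cylinder event $E$.
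\end{theorem}

\paragraph{Comments on the theorems:}
\begin{enumerate}
\item
We do not use the absence of an infinite cluster at $p_c$. If $\P_{p_c}[w\lra\infty]>0$, then \eqref{eq:ratio} is trivial, and both limits equal $\P_{p_c}[E\,|\,w\lra\infty]$ by the monotone coupling and the right-continuity of $p\mapsto\P_p[w\lra\infty]$. In the proofs we therefore assume that all clusters are finite at $p_c$. Proofs that this always holds were announced in 2026; see \cite{Gouere} for $\Z^d$, via the reduction of Kozma and Nitzan \cite{KN}, and \cite{OpenAI} for quasi-transitive graphs.
\item
Symmetry takes the place of quasi-multiplicativity, which we do not prove. So we do not recover the conditional theorem of \cite{BS} on graphs without symmetry. We also do not treat connections to arbitrary distant sets, which \cite{CCHS} allows in high dimensions.
\end{enumerate}

Here is an outline of the proof. The constructions in \cite{Kesten,BS,CCHS} rest on the contraction of products of positive matrices. We use compactness and uniqueness instead. Subsequential limits in \eqref{eq:limits} are restrictions of $\sigma$-finite measures on configurations with one infinite cluster, which we call arm measures. If there were two non-proportional invariant arm measures, there would be two mutually singular ones. We then ask whether an infinite path sampled from one can avoid an independent infinite cluster sampled from the other. A separation inequality, valid on every graph of bounded degree, shows that singularity forces the answer to be yes (Lemma~\ref{l:sep}). But then the path can be attached to a positive fraction of the vertices of the cluster, and this makes the two measures overlap (Lemma~\ref{l:compare}). The contradiction gives Theorem~\ref{thm:unimod}. The same two lemmas yield \eqref{eq:ratio}, which shows that the limits obtained from spheres are translation invariant, and Theorem~\ref{thm:main} follows.

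The separation inequality is proved in Section~\ref{sec:sep}. Its proof borrows from Gladkov's proof of his three-point inequality \cite{Gladkov} the combination of depth-first search, the Cauchy--Schwarz inequality and a decision tree BK inequality. It also uses the conditional correlation inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}.

\section{Arm measures}\label{sec:arm}

Let $\P$ be a product measure on edge configurations, with parameters $p_e\in[0,1]$, under which all clusters are almost surely finite. A Borel measure $\mu$ on configurations is an \emph{arm measure} for $\P$ if the following hold.
\begin{itemize}
\item[{\bf (M1)}]
$\mu$-almost every configuration has exactly one infinite cluster, and $h(x):=\mu[x\lra\infty]$ is finite for all $x\in V$.
\item[{\bf (M2)}]
For every finite set $F$ of edges, $\mu=\P_F\otimes\mu_{F^c}$, where the subscripts denote marginals.
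\end{itemize}
The set function $X\mapsto\mu[X\lra\infty]$ is an analogue of the percolation capacity studied in high dimensions in \cite{ASS}.

If we replace $\P_F$, in both $\P$ and $\mu$, by a product measure that is absolutely continuous with respect to it, we obtain an arm measure for the modified $\P$. In particular, if $\P[\omega_F=\eta]>0$, then
\[
\mu^\eta=\mu[\,\cdot\cap\{\omega_F=\eta\}]\big/\P[\omega_F=\eta]
\]
is an arm measure for $\P[\,\cdot\,|\,\omega_F=\eta]$.

For $K\subset V$ put $g(a,K)=\mu[a\lra\infty\text{ off }K]$. Indices attached to $\mu$ are inherited by $h$ and $g$. By (M2),
\begin{equation}\label{eq:markov}
\mu[C(c)=K,\ a\lra\infty]=\P[C(c)=K]\,g(a,K)\qquad\text{for finite }K.
\end{equation}
Call a function $f\geq 0$ of the configuration \emph{regular decreasing} if it is the non-increasing limit of decreasing functions that depend on finitely many edges. The indicator of $\{x\nlra y\}$ is an example. So is $g(a,C(c))$, since $K_n\uparrow K$ implies $g(a,K_n)\downarrow g(a,K)$ by K\"onig's lemma.

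Besides the FKG and BK inequalities, we need the following result \cite[Theorem~1.5]{BHK}.
\begin{itemize}
\item[{\bf (BHK)}]
Consider percolation with arbitrary edge parameters and distinct vertices $z,c$. Given $z\nlra c$, any two bounded functions of the pair of edge clusters $(C(z),C(c))$ that are increasing in $C(z)$ and decreasing in $C(c)$ are non-negatively correlated.
\end{itemize}

\begin{lemma}\label{l:basic}
Let $\mu$ be an arm measure for $\P$, and let $X,Y,Z\subset V$ be finite.
\begin{itemize}\itemsep0pt
\item[(a)]
If $f$ is regular decreasing, then $\int_{X\lra\infty}f\,d\mu\leq\E[f]\,\mu[X\lra\infty]$.
\item[(b)]
$\mu[\{X\lra Y\}\circ\{Z\lra\infty\}]\leq\P[X\lra Y]\,\mu[Z\lra\infty]$. Almost everywhere, there are no two edge-disjoint infinite open paths, and each $x$ in the infinite cluster has infinitely many open pivotal edges for $\{x\lra\infty\}$.
\item[(c)]
Let $N=\{z\nlra c\}$, and let $A$ be either $\{z\lra y\}$ or $\{y\nlra c\}$. Then
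\[
\mu[N,A,z\lra\infty]\,\P[N]\geq\mu[N,z\lra\infty]\,\P[N,A].
\]
\item[(d)]
Let $Q=Q(\omega)$ be a random set of edges that does not change when an edge outside $Q$ is flipped. Restrict $\mu$ to an event of finite measure determined by $(Q,\omega_Q)$. Then, given $(Q,\omega_Q)$, the edges outside $Q$ are independent with parameters $p_e$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be the edge set of a large ball. By (M2), $\mu$ is a mixture of the probability measures $\P^\xi=\P_F\otimes\delta_\xi$. If $f$ is decreasing and depends only on $F$, then (a) follows from the FKG inequality for $\P^\xi$. The general case follows by dominated convergence. The inequality in (b) follows in the same way from the BK inequality, by first requiring the path from $X$ to $Y$ to lie in $F$.

Taking $X=\{x\}$, $Y=S(x,R)$ and $R\to\infty$ excludes two edge-disjoint infinite paths. Now let $x\lra\infty$ and fix $r$. By compactness, for some $R>r$ there are no two edge-disjoint open paths from $B(x,r)$ to $S(x,R)$. By Menger's theorem, one edge lies on all open paths between these sets. It is pivotal for $\{x\lra\infty\}$ and is not contained in $B(x,r)$. As $r$ is arbitrary, (b) follows.

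For (c), view $\P^\xi$ as percolation on the ball, with additional edges of parameter $1$ between vertices joined in $\xi$. Then $\{z\lra\infty\}$ is the event that $z$ is joined to a fixed set of vertices, so (BHK) gives
\[
\P^\xi[N,A,z\lra\infty]\,\P^\xi[N]\geq\P^\xi[N,z\lra\infty]\,\P^\xi[N,A].
\]
Since $C(z)$ and $C(c)$ are finite under $\P$, we have $\P^\xi[N]\to\P[N]$ and $\P^\xi[N,A]\to\P[N,A]$ uniformly in $\xi$ as the ball grows. Integrating over $\xi$ and using $h(z)<\infty$ proves (c).

For (d), let $A$ be determined by $(Q,\omega_Q)$ and let $F$ be any finite set of edges. The event $A\cap\{Q\cap F=\emptyset\}$ does not depend on $\omega_F$. By (M2), $\omega_F$ has law $\P_F$ on this event.
\end{proof}

Two more facts will be used when $\P=\P_p$ with $0<p<1$. First, opening one edge shows that
\begin{equation}\label{eq:energy}
g(x,K)\geq p\,g(y,K)\qquad\text{for neighbors }x,y\notin K.
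\end{equation}
In particular, $h>0$ everywhere unless $\mu=0$. Second, if $\mu$ and $\mu'$ are arm measures, then so are $(\mu-\mu')^+$ and $(\mu-\mu')^-$. Indeed, these are $(2\varphi-1)^\pm\cdot(\mu+\mu')$ with $\varphi=d\mu/d(\mu+\mu')$, and by (M2), for each finite $F$, the density $\varphi$ has a version that does not depend on $\omega_F$.

\begin{lemma}\label{l:compact}
Let $p_n\to p\in(0,1)$, and assume that all clusters are finite $\P_p$-almost surely. Suppose that either $Y_n=\infty$ for all $n$, or $Y_n\subset V$ and $\rho(w,Y_n)\to\infty$. Suppose also that $\P_{p_n}[w\lra Y_n]>0$. Then there is an arm measure $\mu$ for $\P_p$ such that, along a subsequence,
\[
\frac{\P_{p_n}[E,\ X\lra Y_n]}{\P_{p_n}[w\lra Y_n]}\longrightarrow\mu[E,\ X\lra\infty]
\]
for all cylinder events $E$ and finite $X\subset V$. In particular, $h(w)=1$.
\end{lemma}

\begin{proof}
By the FKG inequality, $\P_{p_n}[x\lra Y_n]\leq p_n^{-\rho(w,x)}\,\P_{p_n}[w\lra Y_n]$. So along a subsequence the ratios converge, for all $E$ and $X$, to $\mu_X[E]$, where the $\mu_X$ are finite measures.

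Let $X\subset X'\subset B(w,R-1)$, and let $n$ be large. Consider those clusters of the configuration restricted to $B(w,R)$ that meet $X'$. Let $A_R$ be the event that at least two of them reach $S(w,R)$. Given an open path from $X'$ to $Y_n$, take its last vertex in one of these clusters, and join that vertex to $X'$ inside its cluster. The resulting path avoids the other clusters. Hence
\[
A_R\cap\{X'\lra Y_n\}\subset\{X'\lra Y_n\}\circ\{X'\lra S(w,R)\},
\]
and by the BK inequality $\mu_{X'}[A_R]\to0$ as $R\to\infty$.

Outside $A_R$, the event $\{X\lra Y_n\}$ coincides with $\{X'\lra Y_n,\ X\lra S(w,R)\}$. Letting $n$ and then $R$ tend to infinity, we see that $\mu_X$ is the restriction of $\mu_{X'}$ to $\{X\lra\infty\}$. Thus, as $X\uparrow V$, the $\mu_X$ increase to a measure $\mu$ whose restriction to $\{X\lra\infty\}$ is $\mu_X$. It satisfies (M1), because two infinite clusters meeting $X'$ force $A_R$ for all large $R$. If $X$ contains the end-vertices of all edges of $F$, then $\{X\lra Y_n\}$ does not depend on $\omega_F$. So $\mu_X$ factorizes as in (M2), and hence so does $\mu$.
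\end{proof}

The next lemma is the main step of the paper. Its proof is postponed to Section~\ref{sec:sep}.

\begin{lemma}[Separation inequality]\label{l:sep}
Let $\mu_1,\mu_2$ be arm measures for $\P$, and let $a,c$ be distinct vertices. Then
\begin{equation}\label{eq:sep}
\int_{c\lra\infty}g_1(a,C(c))\,d\mu_2\ \geq\ h_1(a)h_2(c)-2\Delta\sqrt{h_1(a)h_2(c)\,h_1(c)h_2(a)}.
\end{equation}
\end{lemma}

In words, suppose that the cross ratio $h_1(c)h_2(a)/(h_1(a)h_2(c))$ is small. Then an infinite $\mu_1$-cluster of $a$ is likely to contain an infinite path from $a$ that avoids an independent infinite $\mu_2$-cluster of $c$.

\section{Proof of Theorem~\ref{thm:unimod}}

In this section and the next, $p=p_c\in(0,1)$, $\P=\P_p$, and all clusters are finite $\P$-almost surely.

Mark each edge independently with probability $\varepsilon\in(0,1)$. A hat on a measure denotes its product with the law of the marks. Let $T_x$ be the cluster of $x$ formed by the open unmarked edges, viewed as a subgraph, and let $|T_x|$ be its number of vertices. By Lemma~\ref{l:basic}(b), $T_x$ is finite $\widehat\mu$-almost everywhere for every arm measure $\mu$.

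Given an arm measure $\mu_1$, define the function of the configuration
\[
\zeta(z)=\min\Big\{1,\ \max_{y\sim z}g_1(y,C(z))\Big\}.
\]
Applying \eqref{eq:energy} along a shortest path from $a$ to $C(c)$, we see that
\begin{equation}\label{eq:zeta}
g_1(a,C(c))>0\quad\Longrightarrow\quad\zeta(z)>0\text{ for some }z\in C(c).
\end{equation}

\begin{lemma}\label{l:compare}
Let $\mu_1,\mu_2$ be arm measures with $h_2\leq1$. For every $x\in V$, $\varepsilon\in(0,1)$ and every family $\mathcal T$ of finite subgraphs,
\[
\widehat\mu_1[x\lra\infty,\ T_x\in\mathcal T]\ \geq\ \frac1\Delta\int_{x\lra\infty,\ T_x\in\mathcal T}\ \frac1{|T_x|}\sum_{z\in T_x}\zeta(z)\ d\widehat\mu_2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\mathcal T$ consists of one finite connected subgraph $T\ni x$. Given $T_x=T$, the edges of $T$ are open, and the other edges touching $T$ are independently open with probability $q=p\varepsilon/(1-p+p\varepsilon)$. Let $\P^T$ and $\mu_i^T$ be the measures modified in this way, and let $m_i=\mu_i^T[x\lra\infty]$. The image in configuration space of $\widehat\mu_i$ restricted to $\{T_x=T\}$ is $\widehat\P[T_x=T]\,\mu_i^T$. So it suffices to prove that
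\begin{equation}\label{eq:compare}
\Delta|T|\,m_1\geq\int_{x\lra\infty}\sum_{z\in T}\zeta(z)\,d\mu_2^T.
\end{equation}

Let $\partial T$ be the set of edges $e=\langle z,y\rangle$ with $z\in T$ and $y\notin T$. A union bound over the last exit from $T$ gives $m_2\leq q\Delta|T|$.

For $e=\langle z,y\rangle\in\partial T$, let $C^e$ be the cluster of $x$ after $e$ is closed, and let $f_e=g_1(y,C^e)$. As in \eqref{eq:markov}, the event
\[
\{e\text{ is open},\ C^e\text{ is finite},\ y\lra\infty\text{ off }C^e\}
\]
has $\mu_1^T$-measure $q\,\E^T[f_e]$. On this event, $x\lra\infty$ and every infinite open path from $T$ uses $e$. Some such path uses only one edge of $\partial T$, so the events for different $e$ are disjoint. Therefore $m_1\geq q\sum_e\E^T[f_e]$.

The function $f_e$ is regular decreasing, and $f_e\geq g_1(y,C(x))$. By Lemma~\ref{l:basic}(a) for $\mu_2^T$,
\[
q\Delta|T|\,m_1\geq m_1m_2\geq q\sum_{\langle z,y\rangle\in\partial T}\int_{x\lra\infty}g_1(y,C(x))\,d\mu_2^T .
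\]
This implies \eqref{eq:compare}, since $g_1(y,C(x))=0$ for $y\in T$.
\end{proof}

\begin{theorem}\label{thm:unique}
Let $\Gamma$ be a unimodular group of automorphisms of $G$ with finitely many orbits. There is at most one $\Gamma$-invariant arm measure with $h(w)=1$.
\end{theorem}

\begin{proof}
Suppose that there are two. The positive and negative parts of their difference are mutually singular invariant arm measures $\mu_1,\mu_2$. They satisfy $h_1(w)=h_2(w)$, so both are non-zero. After rescaling, $\beta\leq h_i\leq1$ on $V$ for some $\beta>0$.

We first show that
\begin{equation}\label{eq:kappa}
\kappa:=\sum_j\lambda_j\int_{o_j\lra\infty}\zeta(o_j)\,d\mu_2>0.
\end{equation}
Let $\delta=\beta/(32\Delta^2)$. There are a finite set $F$ of edges and a configuration $\eta$ on $F$ with $h_1^\eta(w)<\delta h_2^\eta(w)$, since otherwise $\mu_1\geq\delta\mu_2$ on $\{w\lra\infty\}$. Let $X$ be the set of end-vertices of edges of $F$. If $a\lra\infty$, then either $a\lra\infty$ off $X$, or $\{a\lra X\}\circ\{X\lra\infty\}$ occurs. Neither of these two events depends on $\omega_F$, so by Lemma~\ref{l:basic}(b),
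\[
|h_i^\eta(a)-h_i(a)|\leq|X|\cdot\P[a\lra X]\longrightarrow0\qquad\text{as }\rho(w,a)\to\infty.
\]
Choose $a\neq w$ with $h_1^\eta(a)\geq\beta/2$ and $h_2^\eta(a)\leq2$. Then
\[
\frac{h_1^\eta(w)\,h_2^\eta(a)}{h_1^\eta(a)\,h_2^\eta(w)}\leq\frac{4\delta}\beta<\frac1{4\Delta^2},
\]
so the right side of \eqref{eq:sep} for $\mu_1^\eta,\mu_2^\eta$ and $c=w$ is positive. Since $\mu_i^\eta$ is bounded by a multiple of $\mu_i$, we get $\mu_2[w\lra\infty,\ g_1(a,C(w))>0]>0$. Now \eqref{eq:zeta} and invariance give \eqref{eq:kappa}.

Apply \eqref{eq:mtp} to
\begin{equation}\label{eq:transport}
f(x,z)=\int_{z\lra\infty,\ x\in T_z}\frac{\zeta(z)}{|T_z|}\,d\widehat\mu_2 .
\end{equation}
As $x\in T_z$ is equivalent to $T_x=T_z$, we obtain, for every $\varepsilon$,
\begin{equation}\label{eq:average}
\sum_j\lambda_j\int_{o_j\lra\infty}\frac1{|T_{o_j}|}\sum_{z\in T_{o_j}}\zeta(z)\,d\widehat\mu_2=\kappa.
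\end{equation}

By Lemma~\ref{l:basic}(d), on $\{o_j\lra\infty\}$ the conditional law of the configuration given the subgraph $C(o_j)$ is the same under $\mu_1$ and $\mu_2$. Hence the two distributions of $C(o_j)$ on this event are mutually singular. So for every $\delta'>0$ there is a family $\mathcal T_j$ of subgraphs, membership in which depends only on the intersection with a fixed ball, such that
\[
\mu_1[o_j\lra\infty,\ C(o_j)\in\mathcal T_j]<\delta',\qquad
\mu_2[o_j\lra\infty,\ C(o_j)\notin\mathcal T_j]<\delta'.
\]
The part of $\{o_j\lra\infty\}$ on which $T_{o_j}$ and $C(o_j)$ differ in that ball has measure tending to $0$ as $\varepsilon\to0$. Thus for small $\varepsilon$ both bounds hold with $T_{o_j}$ in place of $C(o_j)$. Lemma~\ref{l:compare}, \eqref{eq:average} and $\zeta\leq1$ then give
\[
\Delta\,\delta'\sum_j\lambda_j\geq\kappa-\delta'\sum_j\lambda_j,
\]
which is false for small $\delta'$.
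\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unimod}]
Apply Lemma~\ref{l:compact} to any sequence $p_n\searrow p_c$, with $Y_n=\infty$. The resulting arm measure is invariant under all automorphisms of $G$ and has $h(w)=1$. By Theorem~\ref{thm:unique}, it does not depend on the sequence or on the subsequence. Call it $\mu_*$. Then $\P_p[E\,|\,w\lra\infty]\to\mu_*[E,\ w\lra\infty]$ as $p\searrow p_c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:spheres}

Let $G=\Z^d\times H$ and $w=(0,u_0)$, and let $\mathbf e$ be the first unit vector of $\Z^d$. For $v=(x,u)$ put
\[
s(v)=x_1+\dots+x_d,\qquad\ell(v)=s(v)+\rho_H(u_0,u),\qquad Y_n=\{v~:~\ell(v)\geq n\}.
\]
Then $\rho(w,v)$ is the maximum of $\ell(\sigma v)$ over the $2^d$ maps $\sigma$ that change signs of coordinates of $x$. We begin with a ratio limit theorem for the half-spaces $Y_n$.

\begin{lemma}\label{l:ratio}
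For every $a\in V$, $\P[a\lra Y_{n+1}]/\P[a\lra Y_n]\to1$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Suppose that the ratio stays away from $1$ along a subsequence. Along a further subsequence, Lemma~\ref{l:compact}, with $a$ in place of $w$, gives an arm measure $\mu'$. Its translate $\mu''$ by $\mathbf e$ is the limit obtained with $Y_{n+1}$ in the numerator and the same denominator, so $\mu''\leq\mu'$. The arm measure $\mu_1=\mu'-\mu''$ is invariant under the group $\Gamma_0$ of translations that preserve $s$. It satisfies $h_1(a)>0$ and $h_1(v)=h'(v)-h'(v-\mathbf e)$. By telescoping, $\sum_{j\geq0}h_1(v-j\mathbf e)<\infty$ for all $v$. Thus
\begin{equation}\label{eq:tail}
R_J:=\sum_{j\geq J}\sum_{u\in H}h_1((-j\mathbf e,u))\longrightarrow0\qquad\text{as }J\to\infty.
\end{equation}
We will contradict this.

Let $\mu_2$ be a positive multiple of $\mu_*$ with $h_2\leq1$. Take $c=a-j\mathbf e$ with $j\geq1$, and let $\nu=\mu_2[\,\cdot\,|\,c\lra\infty]$. Since $h_2(a)=h_2(c)$ and $g_1(a,\cdot)\leq h_1(a)$, Lemma~\ref{l:sep} gives
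\[
\nu[g_1(a,C(c))>0]\geq1-2\Delta\sqrt{h_1(c)/h_1(a)}.
\]
Fix $j$ so large that $s(c)\leq0$ and the right side exceeds $1-2^{-d-1}$. By \eqref{eq:zeta}, there are a finite set $Z\subset V$ and $\kappa>0$ such that
\begin{equation}\label{eq:good}
\nu[\zeta(z)\geq\kappa\text{ for some }z\in Z\cap C(c)]\geq1-2^{-d-1}.
\end{equation}

Fix $J\geq1$. Let $V_J=\{v:s(v)\leq-J\}$, and let $\phi(T)$ be the fraction of the vertices of $T$ that lie in $V_J$. The function $f$ defined by \eqref{eq:transport} is diagonally $\Gamma_0$-invariant, and $\Delta h_1(x)\geq\sum_zf(x,z)$ by Lemma~\ref{l:compare}. The group $\Gamma_0$ acts freely, and the vertices in \eqref{eq:tail} represent its orbits in $V_J$. So for every $z\in V$,
\[
\Delta R_J\geq\sum_{j\geq J}\sum_{u\in H}\sum_{\gamma\in\Gamma_0}f((-j\mathbf e,u),\gamma z)=\sum_{x\in V_J}f(x,z)=\int_{z\lra\infty}\zeta(z)\,\phi(T_z)\,d\widehat\mu_2 .
\]
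As $\varepsilon\to0$, the $\widehat\nu$-probability that $Z\cap C(c)\subset T_c$ tends to $1$. Summing over $z\in Z$ and using \eqref{eq:good}, we get
\[
\Delta|Z|\,R_J\geq\kappa\,h_2(c)\Big(\liminf_{\varepsilon\to0}\int\phi(T_c)\,d\widehat\nu-2^{-d-1}\Big).
\]
The law of $T_c$ under $\widehat\nu$ is invariant under the $2^d$ sign changes centered at $c$. Every vertex outside a finite set is mapped into $V_J$ by at least one of them, and $|T_c|\to\infty$ in probability as $\varepsilon\to0$. Hence the lower limit is at least $2^{-d}$. So $R_J$ is bounded below by a positive constant independent of $J$, contrary to \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi_n=\P[w\lra S(w,n)]$, $v\in V$ and $n>\rho(w,v)$. If $v\lra S(w,n)$ and $v\nlra S(w,n+1)$, then for some $\sigma$ the maximum of $\ell\circ\sigma$ over $C(v)$ equals $n$. By the FKG inequality, $\P[\sigma v\lra Y_n]\leq p^{-\rho(w,v)}\pi_n$. Therefore Lemma~\ref{l:ratio} gives
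\begin{equation}\label{eq:shell}
\P[v\lra S(w,n),\ v\nlra S(w,n+1)]\leq\sum_\sigma\P[\sigma v\lra Y_n,\ \sigma v\nlra Y_{n+1}]=o(\pi_n).
\end{equation}
The case $v=w$ is \eqref{eq:ratio}.

Let $\gamma$ be a translation, $k=\rho(w,\gamma w)$, and $X$ a finite set. For large $n$, both $\{X\lra S(w,n)\}$ and $\{X\lra S(\gamma w,n)\}$ contain $\{X\lra S(w,n+k)\}$ and are contained in $\{X\lra S(w,n-k)\}$. By \eqref{eq:shell} and \eqref{eq:ratio}, their symmetric difference has probability $o(\pi_n)$. So every arm measure obtained from Lemma~\ref{l:compact} with $p_n=p_c$ and a subsequence of the spheres $S(w,n)$ is translation invariant. By Theorem~\ref{thm:unique}, it equals $\mu_*$. Hence the first limit in \eqref{eq:limits} exists and equals $\mu_*[E,\ w\lra\infty]$, which is the value of the second.
\end{proof}

\section{Proof of the separation inequality}\label{sec:sep}

It remains to prove Lemma~\ref{l:sep}. We return to the general measure $\P$ of Section~\ref{sec:arm}.

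At every vertex, order the incident edges uniformly at random, independently of everything else. From now on, $\E$ and the integrals against $\mu_i$ include the average over these orders. We explore $C(c)$ by depth-first search. Initially only $c$ is visited, and the \emph{active path} consists of $c$. If the last vertex of the active path has an unqueried edge to an unvisited vertex, we query the first such edge; if it is open, its other end is visited and appended to the path. If there is no such edge, we remove the last vertex from the path. The search stops when $a$ is visited or the path is empty. Let $\tau\leq\infty$ be the number of queries, and let $\Phi$ be the event that $a$ is visited.

Let $\mathcal F_t$ be generated by the orders and the first $t\wedge\tau$ answers. Let $\P_t$ and $\mu_{i,t}$ be the measures obtained by fixing these answers, as in the definition of $\mu^\eta$. Then $\mu_{i,t}$ is an arm measure for $\P_t$, and
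\[
\int_A\varphi\,d\mu_i=\E\big[\varphi\,\mu_{i,t}[A]\big]\qquad\text{for $\mathcal F_t$-measurable }\varphi\geq0.
\]
In particular, $\mu_{i,t}[A]$ is a $\P$-martingale whenever $\mu_i[A]<\infty$.

For $0\leq t<\tau$, let $e_t$ be the next edge to be queried, $z_t$ its unvisited end, and $p_t=p_{e_t}$. Let $K_t$ be the cluster of $z_t$ after $e_t$ is closed, and let $N_t=\{c\notin K_t\}$. Define
\begin{gather*}
I(t)=\mu_{2,t}[N_t,\ |K_t|=\infty],\qquad J_i(t)=\mu_{i,t}[N_t,\ a\in K_t,\ |K_t|=\infty],\\
\alpha_t=(1-p_t)I(t),\qquad D_t=\{t<\tau,\ e_t\text{ is open},\ N_t,\ a\in K_t\}.
\end{gather*}
Thus $D_t$ says that $e_t$ is open and pivotal for $\{c\lra a\}$. Set $\alpha_t=0$ for $t\geq\tau$. We also include $t=-1$, with $z_{-1}=c$, $K_{-1}=C(c)$, $N_{-1}$ the sure event, $D_{-1}=\{c\lra a\}$ and $\alpha_{-1}=h_2(c)$. Finally, put
\[
U_i(t)=\mu_{i,t}[c\lra\infty],\qquad
\Lambda=\sum_{t\geq-1}\alpha_t\one_{D_t},\qquad
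L_i=\sum_{t\geq-1}\int_{D_t,\ |K_t|=\infty}\alpha_t\,d\mu_i .
\]
We will prove that
\begin{gather}
\int_{c\lra\infty}g_1(a,C(c))\,d\mu_2\geq h_1(a)h_2(c)-L_1\quad\text{and}\quad L_2\leq h_2(a)h_2(c),\label{eq:s1}\\
L_1\leq\Delta\,\E[\Lambda\,U_1(\tau);\,\Phi],\label{eq:s2}\\
\E[U_1(\tau)^2;\,\Phi]\leq2h_1(a)h_1(c),\label{eq:s3}\\
\E[\Lambda^2]\leq2L_2.\label{eq:s4}
\end{gather}
Together with the Cauchy--Schwarz inequality, these give \eqref{eq:sep}.

\paragraph{Proof of \eqref{eq:s1}:}
Let $W_i(t)=\mu_{i,t}[a\lra\infty,\ c\nlra\infty]$. Suppose that $t<\tau$ and $0<p_t<1$. Almost everywhere, the infinite cluster is unique for both states of $e_t$. So opening $e_t$ creates the event $\{c\lra\infty\}$ exactly when $N_t$ occurs and $K_t$ is infinite. It never creates $\{a\lra\infty,\ c\nlra\infty\}$, and it destroys this event exactly when, in addition, $a\in K_t$. Hence
\[
U_2(t+1)-U_2(t)=(\omega_{e_t}-p_t)I(t),\qquad W_i(t+1)-W_i(t)=-(\omega_{e_t}-p_t)J_i(t).
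\]
These identities are trivial if $p_t\in\{0,1\}$. Thus at step $t\geq0$ the expectation of $U_2W_i$ decreases by $\E[p_t(1-p_t)I(t)J_i(t);\,t<\tau]$, which is the term of $L_i$ with index $t$. Also, $U_2(0)W_i(0)$ equals $h_i(a)h_2(c)$ minus the term with index $-1$. Therefore
\begin{equation}\label{eq:product}
\lim_{t\to\infty}\int_{c\lra\infty}W_i(t)\,d\mu_2=\lim_{t\to\infty}\E[U_2(t)W_i(t)]=h_i(a)h_2(c)-L_i .
\end{equation}
The case $i=2$ gives the bound on $L_2$.

Now let $i=1$. On $\{c\lra\infty\}$, either $\Phi$ occurs and $W_1(t)=0$ for large $t$, or $\tau=\infty$. All queried edges touch $C(c)$, so \eqref{eq:markov} gives $W_1(t)=\E_t[g_1(a,C(c))]$. This is at most $\E_t[f_R]$, where $f_R=g_1(a,C_R)$ and $C_R$ is the cluster of $c$ inside $B(c,R)$. For large $t$, $\E_t[f_R]$ is the average of $f_R$ over the edges that are never queried. By bounded convergence and Lemma~\ref{l:basic}(d), applied for fixed orders to the set of all queried edges, the limit in \eqref{eq:product} is at most $\int_{\tau=\infty}f_R\,d\mu_2$. Since $\{\tau=\infty\}\subset\{c\lra\infty\}$, letting $R\to\infty$ finishes the proof.

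\paragraph{Proof of \eqref{eq:s2}:}
Fix $t\geq-1$ and a configuration with no two edge-disjoint infinite open paths. Condition on the orders at the vertices visited before $z_t$. This determines $\alpha_t$, $K_t$ and whether $D_t$ occurs. Suppose that $D_t$ occurs and $K_t$ is infinite. We claim that $\Phi$ has conditional probability at least $1/\Delta$.

When the search arrives at $z_t$, no other vertex of $K_t$ has been visited. It then stays in $K_t$, either until it visits $a$ or forever. Let $M$ be the open component of $a$ among the currently unvisited vertices of $K_t$. If the search runs forever, the visited vertices contain an infinite open path. The component of $a$ among the vertices that are never visited is then finite, and so $M$ becomes finite at a finite time. In either case, there is a first vertex $x$ such that $x=a$ or the visit to $x$ makes $M$ finite.

If $x\neq a$, then an open edge joins $x$ to $M$. The order at $x$ has not been used yet, so with probability at least $1/\Delta$ this edge comes first. The search then enters the finite set $M$, and cannot leave it before visiting $a$. This proves the claim.

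By the claim and Lemma~\ref{l:basic}(b),
\[
L_1\leq\Delta\sum_{t\geq-1}\int_{D_t,\ \Phi,\ c\lra\infty}\alpha_t\,d\mu_1
=\Delta\sum_{t\geq-1}\E\big[\alpha_t\,\mu_{1,\tau}[D_t,\ c\lra\infty];\,\Phi\big].
\]
Given $\mathcal F_\tau$, on $\Phi$, the event $D_{-1}$ is sure. For $0\leq t<\tau$, the event $D_t$ coincides with $N_t$ if $e_t$ is on the final active path, and is impossible otherwise. So $\mu_{1,\tau}[D_t,\ c\lra\infty]\leq\P_\tau[D_t]\,U_1(\tau)$ by Lemma~\ref{l:basic}(a), and \eqref{eq:s2} follows.

\paragraph{Proof of \eqref{eq:s3}:}
This step is Gladkov's argument \cite[Sections 4 and 6]{Gladkov}, with one vertex moved to infinity. Let $M_t$ be the $\mu_{1,t}\otimes\mu_{1,t}$-measure of the pairs $(\omega',\omega'')$ that have infinite open paths, from $c$ in $\omega'$ and from $a$ in $\omega''$, sharing none of the edges queried so far. Then $M_0=h_1(a)h_1(c)$.

The process $M_t$ is a supermartingale. To see this, fix both configurations outside $e_t$, and let $\chi(i,j)$ be the indicator of the event defining $M_t$ when $\omega'_{e_t}=i$ and $\omega''_{e_t}=j$. The contribution to $\E_t[M_{t+1}]$ is
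\[
(1-p_t)\chi(0,0)+p_t\max\{\chi(1,0),\chi(0,1)\}.
\]
Since $\chi$ is increasing, this is at most the mean of $\chi$ under two independent Bernoulli$(p_t)$ variables, which is the contribution to $M_t$. Thus $\E[M_\tau;\Phi]\leq M_0$.

On $\Phi$, let $c=x_0,\ldots,x_m=a$ be the final active path. All edges from the other visited vertices to unvisited vertices have been queried and are closed. So if $c\lra\infty$ in a configuration $\omega'$ consistent with the answers, there is a least index $k(\omega')$ such that an infinite open path starts at $x_{k(\omega')}$ and continues through unvisited vertices. Such a path uses no queried edge. If $k(\omega')\leq k(\omega'')$, we extend the two paths along the active path to $c$ and to $a$ respectively, and see that $(\omega',\omega'')$ is counted in $M_\tau$. By symmetry, $M_\tau\geq\frac12U_1(\tau)^2$.

\paragraph{Proof of \eqref{eq:s4}:}
We have $\Lambda^2\leq2\sum_t\alpha_t\one_{D_t}\sum_{s\geq t}\alpha_s\one_{D_s}$. So it suffices to show that
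\begin{equation}\label{eq:future}
\sum_{s\geq t}\E_{t+1}[\alpha_s;\,D_t\cap D_s]\leq\mu_{2,t+1}[D_t,\ |K_t|=\infty]
\end{equation}
when $t=-1$, and when $0\leq t<\tau$, $p_t<1$ and $e_t$ is open. (If $p_t=1$, then $\alpha_t=0$.)

Condition on $\mathcal F_{t+1}$ and write $z=z_t$, $K=K_t$, $N=N_t$. For $s\geq t+1$, consider the martingales
\begin{align*}
n_s&=\P_s[N],& r_s&=\P_s[N,\ a\in K],\\
b_s&=\mu_{2,s}[N,\ |K|=\infty],& j_s&=\mu_{2,s}[N,\ a\in K,\ |K|=\infty].
\end{align*}
If $n_s=0$, then all four vanish by Lemma~\ref{l:basic}(a). Put $\psi_s=r_sb_s/n_s$, with $0/0=0$. Then
\begin{equation}\label{eq:psi}
\psi_s\leq j_s,\qquad\psi_{t+1}\geq r_{t+1}b_{t+1}\geq\alpha_t\,\P_{t+1}[D_t].
\end{equation}
The first inequality is Lemma~\ref{l:basic}(c) with $e_t$ closed or, for $t=-1$, Lemma~\ref{l:basic}(a).

Let $\tau'$ be the first time $s\geq t+1$ such that $s=\tau$ or $z$ leaves the active path before $e_s$ is queried. On $D_t$ we have $\tau'=\tau$. We claim that for $t+1\leq s<\tau'$,
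\begin{equation}\label{eq:drift}
\E_s[\psi_{s+1}]-\psi_s\geq\alpha_s\,\P_s[N\cap D_s].
\end{equation}
Sum \eqref{eq:drift} over $t+1\leq s<\tau'\wedge m$, use \eqref{eq:psi} and optional stopping for $j_s$, and let $m\to\infty$. This bounds the left side of \eqref{eq:future} by $j_{t+1}$, which is its right side.

To prove \eqref{eq:drift}, we may assume that $0<p_s<1$, as otherwise both sides vanish. Superscripts $0$ and $1$ on $n,r,b$ denote the values at time $s+1$ when $e_s$ is closed and open, respectively. Let $\P'$ and $\mu'$ be obtained from $\P_s$ and $\mu_{2,s}$ by closing $e_s$ and, if $t\geq0$, also $e_t$. Under these measures the visited end of $e_s$ is joined to $z$. If $t\geq0$, then $N=\{z\nlra c\}$ under these measures, and we put $N'=N\cap\{z_s\nlra c\}$. If $t=-1$, we put $N'=N$. Then $n^0=\P'[N]\geq n_s\geq n^1=\P'[N']$, and
\begin{align*}
r^0&=\P'[N,\ z\lra a],& r^1&=\P'[N',\ z\lra a]+r^*,& r^*&:=\P'[N',\ z_s\nlra z,\ z_s\lra a],\\
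b^0&=\mu'[N,\ z\lra\infty],& b^1&=\mu'[N',\ z\lra\infty]+b^*,& b^*&:=\mu'[N',\ z_s\nlra z,\ z_s\lra\infty].
\end{align*}
In these terms $N_s$ is the event $\{z,c\notin C(z_s)\}$. Hence
\[
\P_s[N\cap D_s]=p_sr^*,\qquad I(s)=\mu'[z,c\notin C(z_s),\ z_s\lra\infty].
\]
If $n^1=0$, both sides of \eqref{eq:drift} vanish, so assume that $n^1>0$.

Condition on an infinite cluster $C(z_s)$ that contains neither $z$ nor $c$. By Lemma~\ref{l:basic}(d), the rest of the configuration is independent percolation on the complement of this cluster, so $N$ has conditional probability at least $n^0$. Thus $b^*\geq n^0I(s)$. Next, (BHK) and Lemma~\ref{l:basic}(c), applied with the event $\{z_s\nlra c\}$, give
\[
\frac{\P'[N',\ z\lra a]}{n^1}\geq\frac{r^0}{n^0},\qquad
\frac{\mu'[N',\ z\lra\infty]}{n^1}\geq\frac{b^0}{n^0}.
\]
For $t=-1$ these are equalities. By the formula for the covariance under a two-point distribution,
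\begin{align*}
\E_s[\psi_{s+1}]-\psi_s
&=p_s(1-p_s)\,\frac{n^0n^1}{n_s}\Big(\frac{r^1}{n^1}-\frac{r^0}{n^0}\Big)\Big(\frac{b^1}{n^1}-\frac{b^0}{n^0}\Big)\\
&\geq p_s(1-p_s)\,\frac{n^0}{n_s}\cdot\frac{r^*b^*}{n^1}
\ \geq\ p_s(1-p_s)\,r^*I(s)=\alpha_s\,\P_s[N\cap D_s].
\end{align*}
This is \eqref{eq:drift}, and Lemma~\ref{l:sep} is proved.\qed

\begin{remark}
\begin{enumerate}\itemsep0pt
\item[(1)]
The square root in \eqref{eq:sep} is of the right order. On $\Z$ with $0<p<1$, the arm measures directed to $-\infty$ and $+\infty$ have $h_1(x)=p^{x}$ and $h_2(x)=p^{-x}$. For $a<c$, the left side of \eqref{eq:sep} is $h_1(a)h_2(c)(1-p^{c-a})$, and the cross ratio is $p^{2(c-a)}$.
\item[(2)]
Because it goes through compactness, the proof gives no rate of convergence in \eqref{eq:limits} or \eqref{eq:ratio}.
\end{enumerate}
\end{remark}

\end{document}
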